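\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\alph*),leftmargin=*}
\setlist[itemize]{leftmargin=*,topsep=2pt,itemsep=2pt,parsep=0pt}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A Renormalization Group Flow for Aperiodic Tilings:\\
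\Large Stable Quasicrystals at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
This paper addresses the question of whether a classical lattice gas with translation invariant, finite range interactions can be a quasicrystal at positive temperature. In every dimension $d\ge2$ we construct a nearest neighbour model with finitely many states per site which, at all low temperatures, has exactly one translation invariant Gibbs state, a continuum of extremal Gibbs states, and no periodic extremal Gibbs state. These properties survive small finite range perturbations. The proof uses a renormalization group flow whose dominant part is written in terms of a background field, and a set of tiles that is designed so that this flow has no relevant direction.
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
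%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The model and the problem}

A classical lattice gas with nearest neighbour \emph{matching rules} on $\Z^d$, $d\ge2$, is specified by a finite set $T$ of states and, for each coordinate direction, a list of the ordered pairs of states that may sit at the ends of a bond. A \emph{pattern} is a $T$--valued function on a set of sites. A \emph{configuration} is a pattern on all of $\Z^d$, or on a torus
\[
\Lambda=\Z^d/N\Z^d .
\]
A bond is \emph{broken} if it carries a pair that is not on the list. A pattern without broken bonds is \emph{legal}, and a legal configuration on $\Z^d$ is a \emph{tiling}. We write $H(\sigma)$ for the number of broken bonds of $\sigma$ and $D(\sigma)$ for the set of their endpoints, which we call \emph{defects}. Then
\begin{equation}\label{eqHD}
\tfrac12|D(\sigma)|\le H(\sigma)\le d\,|D(\sigma)| .
\end{equation}

Distances are measured in the maximum norm, $Q_\rho(v)$ is the cube of sites within distance $\rho$ of $v$, and $Q_\rho=Q_\rho(0)$. If $f$ is a function of patterns on $Q_\rho$, then $\|f\|$ is its supremum norm and $f_v(\sigma)$ is its value on the pattern that $\sigma$ shows on $Q_\rho(v)$. We study the Hamiltonian
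\begin{equation}\label{eqA}
A(\sigma)=H(\sigma)+\sum_v h_v(\sigma),
\end{equation}
where the perturbation $h$ is a small real function of patterns on some cube $Q_R$. The pure phases at inverse temperature $\beta$ are the extremal Gibbs states of $\beta A$. See \cite{Geo}. A Gibbs state is \emph{periodic} if it is invariant under a subgroup of finite index of $\Z^d$.

There are matching rules that admit tilings, but no periodic ones \cite{Ber,Rob}. Radin \cite{Rad} read them as lattice gases without periodic ground states. This raised the question of whether a translation invariant, finite range interaction can produce non--periodic order \emph{at positive temperature}, in the sense that a translation invariant Gibbs state decomposes into non--periodic pure phases\footnote{Rigid interfaces \cite{Dob} also give non--periodic Gibbs states, but these do not occur in the decomposition of a translation invariant state.}. See \cite{Mi3} for a review and \cite{KR} for simulations.

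Non--periodic order at positive temperature is known for interactions of infinite range: summable ones \cite{EM} and, in three dimensions, exponentially decaying ones \cite{EMZ}. Mi\c{e}kisz \cite{Mi1} found a planar finite range model having Gibbs states whose period exceeds any given bound once the temperature is low enough. This leaves open what happens at a fixed temperature. Taati \cite{Taa} has announced a finite range example in four dimensions, built from a probabilistic cellular automaton. The automaton of G\'acs \cite{Gac} also maintains a hierarchical structure in the presence of noise. Stability is delicate even at zero temperature. Non--periodic ground states can be destroyed by arbitrarily small chemical potentials \cite{MR}, while the example of \cite{Mi2} withstands nearest neighbour perturbations. To our knowledge, no finite range model in two or three dimensions has been shown to lack periodic pure phases at a positive temperature, and in no dimension has this property been shown to be stable. Theorems \ref{thmTiles} and \ref{thmMain} give both conclusions for every $d\ge2$. For $d=1$ the Gibbs state is unique, so the range of dimensions is optimal.

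The obstacle is a relevant direction of the renormalization group. Thermal fluctuations give every local pattern a small free energy, which acts as a chemical potential. In a hierarchical tiling these chemical potentials add up over the large building blocks. If the totals for different blocks drift apart, then at some scale it pays to break the rules.

Our approach resembles the parabolic flow of Balaban, Feldman, Kn\"orrer and Trubowitz for the Bose gas \cite{BFKT}. They write the dominant part of each effective action as a function of a \emph{background field}, which lives on the original fine lattice and is the composition of the critical fields of all previous steps. The dominant part therefore passes through a step without being expanded again. The corrections come from a fluctuation integral and are measured in norms adapted to the current scale, and those that could grow are localized. In \cite{BFKT} localization produces a chemical potential that grows geometrically and brings the flow to an end. We adopt their terminology, though none of their estimates. We choose the matching rules so that localization produces only a constant and terms that sit on defects. As a result the flow continues forever.

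\subsection{Hypotheses on the starting point}

The flow uses only four properties of the matching rules.

\begin{definition}[Admissible rules]\label{defAdm}
Matching rules are \emph{admissible} if there are integers $c,L\ge2$ such that the following hold for every integer $\rho\ge1$.
\begin{enumerate}
\item \emph{Hierarchy.} Tilings exist. For each $k\ge1$ there is a continuous map $g_k$ from tilings to $(\Z/L^k\Z)^2$, and translating a tiling by $v$ adds $(v_1,v_2)$ to $g_k$.
\item \emph{Repair.} For each pattern $\pi$ on $Q_{c\rho}$ whose defects lie in $Q_\rho$, there is a legal pattern $\pi^\circ$ on $Q_{c\rho}$ that agrees with $\pi$ outside $Q_{c\rho-1}$.
\item \emph{Low complexity.} At most $c\rho^2$ patterns on $Q_\rho$ extend to legal patterns on $Q_{c\rho}$.
\item \emph{Localization.} To each complex function $f$ of patterns on $Q_\rho$ one can assign, linearly, a number $\bar f$ and a function $\hat f$ of patterns on $Q_{c\rho}$ such that $|\bar f|\le\|f\|$, $\|\hat f\|\le2\|f\|$, $\hat f$ vanishes on legal patterns, and
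\[
\sum_{v\in\Lambda}f_v(\sigma)=N^d\bar f+\sum_{v\in\Lambda}\hat f_v(\sigma)
\]
for every configuration $\sigma$ on every torus with $N\ge10c\rho$.
\end{enumerate}
\end{definition}

Part (d) implies that the number of occurrences of any local pattern differs from its ideal value by at most a constant times the number of defects. It is a form of the strict boundary condition of \cite{Mi2}, required for patterns of all sizes.

\subsection{Background fields}

Fix admissible rules and the range $R\ge1$ of the perturbation. Fix a multiple $\ell$ of $20cR$ so large that
\begin{equation}\label{eqEll}
\sum_{j\ge1}(2\ell^d)^j\,e^{-\ell^j/(40c)}\le\tfrac18 ,
\end{equation}
and set
\[
\ell_n=\ell^n,\qquad r_n=\frac{\ell_{n+1}}5,\qquad \rho_n=\frac{\ell_{n+1}}{20c},\qquad \eta_n=2^{-n}\ell_n^{-d}.
\]
Then $\rho_n\ge R$ and
\begin{equation}\label{eqScales}
4c\ell_n\le 2c\ell_n+2c\rho_n\le r_n .
\end{equation}
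Whenever we work at scale $n$ on a torus, $N$ is a multiple of $10\ell_{n+1}$.

\begin{definition}[Islands and background fields]\label{defBg}
\ 
\begin{enumerate}
\item An \emph{$n$--island} of a set $D$ of sites is a nonempty subset $I\subset D$ of diameter at most $\ell_n$ whose distance from $D\setminus I$ exceeds $r_n$. Its \emph{anchor} is its first point in lexicographic order\footnote{On the torus, first lift $I$ to a set of the same diameter in $\Z^d$.}.
\item The set $D$ is \emph{$n$--clustered} if it has no $k$--island with $k<n$. We denote by $\cB_n$ the set of configurations whose defect set is $n$--clustered.
\item Fix a choice of $\pi\mapsto\pi^\circ$ in Definition \ref{defAdm}.b for $\rho=\ell_n$, and use it on all translates of the cube. The configuration $\bP_n\sigma$ is obtained from $\sigma$ by replacing the pattern $\pi$ on $Q_{c\ell_n}(v)$ with $\pi^\circ$, for every anchor $v$ of an $n$--island of $D(\sigma)$.
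\item The \emph{background fields} of $\sigma$ are given by the composition law
\[
\phi_0(\sigma)=\sigma,\qquad \phi_{n+1}(\sigma)=\bP_n\,\phi_n(\sigma).
\]
\end{enumerate}
\end{definition}

Distinct $n$--islands are more than $r_n$ apart. By \eqref{eqScales}, the cubes in part (c) are disjoint and contain no defects besides those of their own islands. So $\bP_n$ deletes the $n$--islands from the defect set and creates no defects. It commutes with translations, and $(\bP_n\sigma)(v)$ depends only on $\sigma$ in $Q_{\ell_{n+1}}(v)$.

The removal of isolated islands, scale by scale, is due to G\'acs \cite{Gac}. It is applied to tilings with independent random errors in \cite{DRS}. For the summation of contours scale by scale see, for example, \cite{BK}.

\subsection{Norms for the corrections}

\begin{definition}[Interactions]
An \emph{interaction} on $\Lambda$ is a translation covariant family of complex functions $E(X,\phi)$, indexed by the nonempty sets $X\subset\Lambda$, with $E(X,\phi)$ depending only on $\phi|_X$. We write $E(\phi)=\sum_XE(X,\phi)$ and
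\[
\|E\|_n=\sum_{X\ni0}e^{\lambda_n(X)}\,\|E(X,\cdot)\|,\qquad
\lambda_n(X)=\frac{\diam X}{\ell_n}+\frac{|X|}{\ell_n^d}.
\]
\end{definition}

Note that $\lambda_{n+1}\le\lambda_n/\ell$, and that $\lambda_n(X\cup Y)\le\lambda_n(X)+\lambda_n(Y)$ when $X$ meets $Y$.

\subsection{The main results}

\begin{theorem}[Tiles]\label{thmTiles}
Admissible matching rules exist in every dimension $d\ge2$.
\end{theorem}

\begin{theorem}[Quasicrystals]\label{thmMain}
Let the matching rules be admissible and let $R\ge1$. There are $\beta_0$ and $C$ such that the following hold for the Hamiltonian \eqref{eqA} whenever
\begin{equation}\label{eqSmall}
\beta\ge\beta_0\qquad\text{and}\qquad\|h\|\le\tfrac1{16}(3cR)^{-d}.
\end{equation}
\begin{enumerate}
\item There is exactly one translation invariant Gibbs state $\nu$. The pressure is real analytic in $\beta$.
\item For $\nu$--almost every $\sigma$, the background fields $\phi_n(\sigma)$ converge, site by site, to a tiling $\phi_\infty(\sigma)$. The probability that $\sigma$ and $\phi_\infty(\sigma)$ differ at a given site is at most $C/\beta$.
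\item No extremal Gibbs state is periodic.
\item The decomposition of $\nu$ into extremal Gibbs states has no atoms, so there is a continuum of pure phases. Almost every component is invariant under no translation $v$ with $(v_1,v_2)\neq0$.
\end{enumerate}
\end{theorem}

Theorem \ref{thmMain} is derived from the following representation. The dominant part of each effective action is the original Hamiltonian, evaluated at the background field.

\begin{theorem}[The flow]\label{thmFlow}
Let the matching rules be admissible and assume \eqref{eqSmall}, with $\beta_0$ sufficiently large, depending only on the rules and $R$. Let $n\ge0$, let $N$ be a multiple of $10\ell_{n+1}$, and let $E_0$ be an interaction on $\Lambda$ with $\|E_0\|_0\le1$. There exist
\begin{itemize}
\item interactions $E_1,\dots,E_n$ with $\|E_k\|_k\le\eta_k$, and
\item a number $w_n$ with $|w_n|\le\beta+2$,
\end{itemize}
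such that the effective actions $\cA_k=-\beta A+E_0+\dots+E_k$ obey, for all $\phi\in\cB_n$,
\begin{gather}
\sum_{\sigma:\ \phi_n(\sigma)=\phi}e^{\cA_0(\sigma)}=e^{\cA_n(\phi)},\label{eqFlow}\\
\big|\cA_n(\phi)-N^dw_n+\beta H(\phi)\big|\le\tfrac\beta4|D(\phi)|+N^d\eta_n .\label{eqDom}
\end{gather}
If $E_0$ is real, or depends analytically on a parameter, then the same is true of $w_n$.
\end{theorem}

\begin{remark}
The set $T$ that we construct is very large. The order is of the hierarchical, limit--periodic kind, as for Robinson's tiles. For $d\ge3$ the tilings are stacks of identical planar layers. We make no claim about the Robinson or Penrose rules themselves.
\end{remark}

\subsection{Outline}

\begin{itemize}
\item In \S\ref{secBg} we identify and count the configurations with a given background field.
\item In \S\ref{secStep} we carry out one step of the flow and prove Theorem \ref{thmFlow}.
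\item In \S\ref{secGibbs} we pass to infinite volume and prove Theorem \ref{thmMain}.
\item Theorem \ref{thmTiles} is proven in Appendix \ref{appTiles}. Hierarchy and repair come from the self--simulating tile sets of Durand, Romashchenko and Shen \cite{DRS}. The new ingredient is Lemma \ref{lemBal}, which yields localization.
\item The bound on logarithms used in \S\ref{secStep} is in Appendix \ref{appLog}.
\end{itemize}

\noindent
Constants called $C$ may change from line to line. They depend on the rules, on $R$ and on $\ell$, but not on $n$, $N$, $\beta$ or $h$.

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Background Field and its Fluctuations}\label{secBg}
%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{definition}[Fluctuations]
\ 
\begin{enumerate}
\item A \emph{fluctuation} of scale $n$ is a pair $\gamma=(v,\pi)$, where $\pi$ is a pattern on $Q_\gamma=Q_{c\ell_n}(v)$ whose defect set $D_\gamma$ is nonempty, $n$--clustered, of diameter at most $\ell_n$, and has anchor $v$.
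\item A set $\Gamma$ of fluctuations \emph{fits} a configuration $\phi$ if $\phi|_{Q_\gamma}=\pi^\circ$ for each $\gamma=(v,\pi)\in\Gamma$, and the sets $D(\phi)$ and $D_\gamma$, $\gamma\in\Gamma$, have mutual distances greater than $r_n$. In that case $\phi^\Gamma$ is obtained from $\phi$ by putting the pattern $\pi$ on $Q_\gamma$, for each $\gamma\in\Gamma$.
\end{enumerate}
\end{definition}

Since $\pi$ and $\pi^\circ$ agree on the boundary of the cube, the broken bonds of $\phi^\Gamma$ are those of $\phi$ together with those of the inserted patterns.

\begin{proposition}\label{propFibre}
\ 
\begin{enumerate}
\item $\bP_n$ maps $\cB_n$ into $\cB_{n+1}$. In particular $\phi_n(\sigma)\in\cB_n$ for all $\sigma$.
\item For $\phi\in\cB_{n+1}$, the map $\Gamma\mapsto\phi^\Gamma$ is a bijection from the sets that fit $\phi$ onto $\{\psi\in\cB_n:\bP_n\psi=\phi\}$.
\end{enumerate}
\end{proposition}

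\begin{proof}
We use one observation. If a set is a union of parts with mutual distances greater than $r_n$, then for $k\le n$ its $k$--islands are exactly the $k$--islands of the parts.

(a) For $\psi\in\cB_n$, take as parts the $n$--islands of $D(\psi)$ and the remainder $D(\bP_n\psi)$. All parts are then $n$--clustered, and the remainder has no $n$--island.

(b) If $\Gamma$ fits $\phi$, take as parts $D(\phi)$ and the $D_\gamma$. It follows that $\phi^\Gamma\in\cB_n$ and that its $n$--islands are the $D_\gamma$. So $\bP_n\phi^\Gamma=\phi$, and $\phi^\Gamma$ determines $\Gamma$. Conversely, if $\psi\in\cB_n$ and $\bP_n\psi=\phi$, then the anchors of the $n$--islands of $D(\psi)$, with the patterns around them, form a set $\Gamma$ that fits $\phi$, and $\psi=\phi^\Gamma$.
\end{proof}

\begin{lemma}\label{lemCluster}
If $D$ is $n$--clustered, $v\in D$ and $k\le n$, then $|D\cap Q_{\ell_k/4}(v)|\ge2^k$.
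\end{lemma}

\begin{proof}
The case $k=0$ is clear. Assume the claim for some $k<n$. The set $D\cap Q_{\ell_k/2}(v)$ is not a $k$--island, so there is a $v'\in D$ with $\ell_k/2<|v-v'|\le\ell_k/2+r_k$. The cubes of radius $\ell_k/4$ about $v$ and $v'$ are disjoint and each contains at least $2^k$ points of $D$. As $\ell\ge15$, both lie in $Q_{\ell_{k+1}/4}(v)$.
\end{proof}

For $k\le n$, partition the torus into cubes of side $\ell_k$, called \emph{$k$--blocks}, in such a way that the partitions are nested.

\begin{lemma}\label{lemCount}
Let $U$ be a union of $b$ $n$--blocks. Consider the configurations whose defects within distance $c\ell_n$ of $U$ are contained in some $n$--clustered set of $j$ sites. They have at most $e^{C(n+1)b+Cj}$ different restrictions to $U$.
\end{lemma}

\begin{proof}
Call a $k$--block in $U$ \emph{dirty} if there is a defect within distance $c\ell_k$ of it, and \emph{clean} otherwise. By Definition \ref{defAdm}.c, a clean $k$--block carries one of at most $c\ell_k^2$ patterns.

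In the $n$--clustered set choose a maximal subset with mutual distances greater than $\ell_k/2$. By Lemma \ref{lemCluster} it has at most $2^{-k}j$ points. Each dirty $k$--block is within distance $(c+1)\ell_k$ of one of them. So there are at most $C2^{-k}j$ dirty $k$--blocks.

We describe the pattern on $U$ from the top down, starting with the $n$--blocks. For a clean block, or a single site, we record the pattern. For a dirty $k$--block with $k\ge1$, we record that it is dirty and examine its $\ell^d$ subblocks. An examined $k$--block receives one of at most $c\ell_k^2+|T|\le e^{C(k+1)}$ symbols, and for $k<n$ at most $C2^{-k}j$ $k$--blocks are examined. The logarithm of the number of records is therefore at most
\[
C(n+1)b+C\sum_{k<n}(k+1)2^{-k}j\le C(n+1)b+Cj .\qedhere
\]
\end{proof}

\begin{corollary}\label{corCount}
\ 
\begin{enumerate}
\item At most $\exp\{C(n+1)N^d\ell_n^{-d}+Cj\}$ configurations in $\cB_n$ have exactly $j$ defects.
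\item Consider the fluctuations $\gamma$ of scale $n$ that have a given anchor, have $|D_\gamma|=j$, and fit at least one configuration. There are none if $j<2^n$, and at most $e^{Cj}$ otherwise.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Take $U=\Lambda$.

(b) The first claim follows from Lemma \ref{lemCluster}. Let $v$ be the anchor and let $U$ be the union of the $b\le(2c+2)^d$ $n$--blocks that meet $Q_{c\ell_n}(v)$. If $\gamma$ fits $\phi$, then by \eqref{eqScales} the defects of $\phi^\gamma$ within distance $c\ell_n$ of $U$ belong to $D_\gamma$. Apply Lemma \ref{lemCount} and use $n+1\le2^n\le j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{One Renormalization Group Step}\label{secStep}
%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we assume \eqref{eqSmall} and are given interactions $E_0,\dots,E_n$ with $\|E_k\|_k\le\eta_k$. By Proposition \ref{propFibre}.b, for $\phi\in\cB_{n+1}$,
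\begin{equation}\label{eqStep}
\sum_{\psi\in\cB_n:\ \bP_n\psi=\phi}e^{\cA_n(\psi)}=e^{\cA_n(\phi)}\,\cF_n(\phi),
\qquad
\cF_n(\phi)=\sum_{\Gamma\text{ fits }\phi}e^{\cA_n(\phi^\Gamma)-\cA_n(\phi)} .
\end{equation}
The first factor is the contribution of the background field and the second is the ``fluctuation sum''. We use the last formula to define $\cF_n(\phi)$ for every configuration $\phi$. To estimate it we first localize the action.

\begin{lemma}\label{lemLoc}
If $\beta_0\ge32\,d!\,(3c)^d$, then
\[
\cA_n=N^dw_n-\beta H+\cL_n+\cE_n ,
\]
where
\begin{enumerate}
\item $w_n$ is a number with $|w_n|\le\beta+2$.
\item $\cL_n$ is a sum of terms, each of which depends on the pattern in a cube of radius at most $c\rho_n$ and vanishes if that pattern is legal. The supremum norms of the terms whose cube contains a given site add up to at most $\beta/4$.
\item $\cE_n$ is an interaction with $\sum_{X\ni0}e^{3\lambda_{n+1}(X)}\|\cE_n(X,\cdot)\|\le\frac18\eta_{n+1}$.
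\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cE_n$ consist of the terms of $E_0+\dots+E_n$ with $\diam X>\rho_n$. For such $X$ and $k\le n$,
\[
3\lambda_{n+1}(X)\le\tfrac12\lambda_k(X)\le\lambda_k(X)-\frac{\ell^{\,n+1-k}}{40c}.
\]
Since $\eta_k=(2\ell^d)^{n+1-k}\eta_{n+1}$, part (c) follows from \eqref{eqEll}.

By translation covariance, $\cA_n+\beta H-\cE_n$ is the sum of $\sum_vf_v$ over the following functions $f$ of patterns on cubes $Q_\rho$ with $\rho\le\rho_n$:
\begin{itemize}
\item $f=-\beta h$, with $\rho=R$;
\item $f=E_k(X,\cdot)/|X|$, with $\rho=\max\{1,\diam X\}$, for $k\le n$, $X\ni0$ and $\diam X\le\rho_n$.
\end{itemize}
Apply Definition \ref{defAdm}.d to each of them. Let $w_n$ be the sum of the numbers $\bar f$, and $\cL_n$ the sum of the functions $\hat f_v$. Then $|w_n|\le\beta\|h\|+\sum_k\eta_k$, which gives (a).

A site lies in the cubes of at most $(3c\rho)^d$ translates of $\hat f$. Also $\max\{1,\diam X\}^d\le d!\,\ell_k^d\,e^{\lambda_k(X)}$. So the sum in (b) is at most
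\[
2(3c)^d\Big(\beta\|h\|R^d+d!\sum_k\ell_k^d\eta_k\Big)\le\frac\beta8+4\,d!\,(3c)^d\le\frac\beta4 .\qedhere
\]
\end{proof}

\begin{proposition}\label{propFluct}
If $\beta_0$ is large enough, independently of $n$ and $N$, there is an interaction $E_{n+1}$ with $\|E_{n+1}\|_{n+1}\le\eta_{n+1}$ such that $\cF_n(\phi)=e^{E_{n+1}(\phi)}$ for all $\phi$.
\end{proposition}

\begin{proof}
For a fluctuation $\gamma=(v,\pi)$ that fits $\phi$, set
\[
\zeta(\gamma,\phi)=\exp\big\{-\beta H(\pi)+\cL_n(\phi^\gamma)-\cL_n(\phi)\big\}.
\]
Only the terms of $\cL_n$ whose cubes meet $Q_\gamma$ contribute. By \eqref{eqScales} those cubes lie in $Q_{r_n}(v)$, where $\phi$ has no defect. So these terms vanish at $\phi$, and at $\phi^\gamma$ they vanish unless their cube meets $D_\gamma$. By Lemma \ref{lemLoc}.b and \eqref{eqHD},
\begin{equation}\label{eqZeta}
|\zeta(\gamma,\phi)|\le e^{-\beta|D_\gamma|/4}.
\end{equation}
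Both $\zeta(\gamma,\phi)$ and the condition that $\gamma$ fit $\phi$ depend only on the pattern of $\phi$ in
\[
X_\gamma=Q_{\ell_{n+1}/2}(v).
\]

If $\Gamma$ fits $\phi$, then by \eqref{eqScales} no cube of $\cL_n$ meets two of the cubes $Q_\gamma$, $\gamma\in\Gamma$. Expanding the factor that contains $\cE_n$, we obtain
\begin{equation}\label{eqMayer}
\cF_n(\phi)=\sum_{\Gamma\text{ fits }\phi}\ \sum_{\mathcal X}\ \prod_{\gamma\in\Gamma}\zeta(\gamma,\phi)\prod_{X\in\mathcal X}\Big(e^{\cE_n(X,\phi^\Gamma)-\cE_n(X,\phi)}-1\Big),
\end{equation}
where $\mathcal X$ runs over the families of nonempty subsets of $\Lambda$. We apply Lemma \ref{lemLog} at scale $n+1$. The objects are
\begin{itemize}
\item the fluctuations $\gamma$ that fit at least one configuration, with support $X_\gamma$ and weight $e^{-\beta|D_\gamma|/4}$, and
\item the sets $X$, with support $X$ and weight $4\|\cE_n(X,\cdot)\|$.
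\end{itemize}
Extend the summand of \eqref{eqMayer} by zero to the $\Gamma$ that do not fit $\phi$. By \eqref{eqZeta}, and since $|e^z-1|\le2|z|$ for $|z|\le1$, it is bounded by the product of the weights. It factorizes over families with disjoint supports, because the factor belonging to $X$ involves only fluctuations whose cubes meet $X$, and two fluctuations with disjoint supports have defect sets more than $r_n$ apart. It depends on $\phi$ only in the union of the supports.

It remains to check \eqref{eqLogHyp} with $\eta=\eta_{n+1}$. By Lemma \ref{lemLoc}.c, the sets $X$ contribute at most $\frac12\eta_{n+1}$. We have $\lambda_{n+1}(X_\gamma)\le1+2^d$. So, by Corollary \ref{corCount}.b, the fluctuations contribute at most
\[
(2\ell_{n+1})^d\,e^{3(1+2^d)}\sum_{j\ge2^n}e^{(C-\beta/4)j}.
\]
If $\beta_0$ is large, this is at most $\frac12\eta_{n+1}$ for all $n\ge0$. The terms $E_{n+1}(X,\phi)$ supplied by Lemma \ref{lemLog} depend only on $\phi|_X$, are translation covariant, and obey the required bound.
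\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFlow}]
Construct $E_1,\dots,E_n$ by Proposition \ref{propFluct}. The composition law and \eqref{eqStep} give \eqref{eqFlow} by induction. Lemma \ref{lemLoc} gives $w_n$ and \eqref{eqDom}, since a term of $\cL_n$ vanishes unless its cube contains a defect. Reality and analyticity are preserved by the linear maps of Definition \ref{defAdm}.d\footnote{By taking real parts and extending linearly, we may assume that these maps send real functions to real quantities. Those constructed in Appendix \ref{appTiles} do.} and by Lemma \ref{lemLog}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Gibbs States}\label{secGibbs}
%%%%%%%%%%%%%%%%%%%%%%%%%%

For real $E_0$, let $Z=\sum_\sigma e^{\cA_0(\sigma)}$ be the partition function on $\Lambda$, and let $Z(j)$ be the part of the sum in which $|D(\phi_n(\sigma))|\ge j$.

\begin{lemma}\label{lemZ}
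Under the hypotheses of Theorem \ref{thmFlow}, with $E_0$ real and $\beta_0$ large,
\begin{align*}
\log Z(j)&\le N^dw_n+C(n+1)N^d\ell_n^{-d}-\tfrac\beta8j,\\
\log Z&\ge N^dw_n-N^d\ell_n^{-d}-C\beta N^{d-1}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eqDom} and \eqref{eqHD}, $\cA_n(\phi)\le N^dw_n+N^d\eta_n-\frac\beta4|D(\phi)|$. Sum \eqref{eqFlow} over $\phi$, using Corollary \ref{corCount}.a. This gives the first bound.

For the second, restrict a tiling to a box of side $N$ and regard it as a configuration on $\Lambda$. It has at most $2dN^{d-1}$ defects, and so does its $n^{\rm th}$ background field $\phi$. Now use $Z\ge e^{\cA_n(\phi)}$ and \eqref{eqDom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
(a) Let $f$ be any real local function, and let $p(t)$ be the pressure for the weight $\exp\{-\beta A+t\sum_vf_v\}$. There is a $t_0>0$, independent of $N$, such that $E_0=t\sum_vf_v$ has $\|E_0\|_0\le1$ for all complex $|t|<t_0$. Take $N=10\ell_{n+1}$ and let $n\to\infty$. The functions $w_n(t)$ are analytic and uniformly bounded on this disc. By Lemma \ref{lemZ} they converge to $p(t)$ for real $t$. By Vitali's theorem $p$ is analytic near zero. Choosing for $f$ the energy per site gives analyticity in $\beta$.

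Translation invariant Gibbs states exist, and by the variational principle each of them obeys $p(t)\ge p(0)+t\,\nu(f)$ for real $t$. See \cite[Chapters 15 and 16]{Geo}. Hence $\nu(f)=p'(0)$. As $f$ is arbitrary, $\nu$ is unique.

(b) Take $E_0=0$ and fix $n$. By Lemma \ref{lemZ} there is a number
\[
\delta_n=\frac{C(n+1)}{\beta\,\ell_n^d}
\]
such that $Z(\delta_nN^d)/Z\le\exp\{-N^d\ell_n^{-d}+C\beta N^{d-1}\}$. Since the interaction has finite range, the $\nu$--probability of a pattern on a box of side $N$ is at most $e^{C\beta N^{d-1}}$ times its probability on the torus. Since $\phi_n$ is a local map, the background fields computed in $\Z^d$ and on the torus agree on the box outside a boundary layer whose width is independent of $N$. Letting $N\to\infty$, we conclude that
\begin{equation}\label{eqDensity}
\nu\big(0\in D(\phi_n)\big)\le\delta_n .
\end{equation}
By Lemma \ref{lemCluster}, each $n$--island of $D(\phi_n)$ has at least $2^n$ points. So the anchors of these islands have density at most $2^{-n}\delta_n$, and
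\[
\nu\big(\phi_{n+1}(0)\ne\phi_n(0)\big)\le(3c\ell_n)^d\,2^{-n}\delta_n\le\frac C\beta\,(n+1)2^{-n}.
\]
The sum over $n$ is at most $C/\beta$. By the Borel--Cantelli lemma each site changes only finitely often. By \eqref{eqDensity} the limit has no defects.

(c) The functions $G_k=g_k\circ\phi_\infty$ are defined on a translation invariant set of full $\nu$--measure, and translation by $v$ adds $(v_1,v_2)$ to them. Let $\nu'$ be a periodic Gibbs state. The average of its finitely many translates is $\nu$, so $G_k$ is also defined $\nu'$--almost surely. There is an $m\ge1$ such that both $\nu'$ and $G_k$ are invariant under $m\Z^d$. For a translation invariant measure, invariant events agree almost surely with tail events \cite[Proposition 14.9]{Geo}. So if $\nu'$ is extremal, every $G_k$ is almost surely constant. Then each period $v$ of $\nu'$ has $(v_1,v_2)\in L^k\Z^2$ for all $k$, that is, $v_1=v_2=0$. This is impossible for a periodic state.

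(d) For the same reason, $G=(G_k)_{k\ge1}$ is almost surely constant under almost every extremal component of $\nu$. Such a component can be invariant under $v$ only if $v_1=v_2=0$. By translation invariance $G_k$ is uniformly distributed under $\nu$, so the law of $G$ has no atoms. Hence the decomposition has none.
\end{proof}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Tiles}\label{appTiles}
%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Simulations}

A \emph{tile set} is a finite set of quadruples of colours, attached to the west, east, south and north edges of a unit square. It defines matching rules on $\Z^2$, in which neighbouring tiles must give the same colour to their common edge. An \emph{$L$--grid} is a translate of the standard partition of $\Z^2$ into $L\times L$ squares.

\begin{definition}[Simulation]\label{defSim}
A \emph{simulation of $T'$ by $T$ with zoom $L$} is an injective map $S$ from $T'$ to legal $L\times L$ patterns over $T$, called \emph{macrotiles}, such that
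\begin{enumerate}
\item $S(t)$ and $S(t')$ match along a given side if and only if $t$ and $t'$ do, and
\item for every legal pattern over $T$ on a rectangle there is an $L$--grid such that an $L\times L$ square in the rectangle carries a macrotile if and only if it belongs to the grid.
\end{enumerate}
\end{definition}

If both sides of the rectangle are at least $2L$, it contains a grid square, and so the grid is unique. We apply $S$ to patterns tile by tile. A composition of simulations is a simulation. To get (b), decode the macrotiles in a legal rectangle and apply (b) to the resulting legal rectangle. A composite macrotile can only occur aligned with the first grid, and it decodes to a macrotile of the second simulation.

\begin{definition}[Tiles with positions]
Let $M$ be even and let $\Delta$ be a finite set. In an \emph{$(M,\Delta)$ tile set}, every tile has a \emph{position} $z\in(\Z/M\Z)^2$ and symbols $\mathsf w,\mathsf e,\mathsf s,\mathsf n\in\Delta$, and its four colours are $(z,\mathsf w)$, $(z+e_1,\mathsf e)$, $(z,\mathsf s)$, $(z+e_2,\mathsf n)$.
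\end{definition}

\subsection{Balancing}

The next lemma lets a macrotile transmit and check its symbols in such a way that counting its tiles reveals nothing about them. The device, adding masks that are pairwise independent, is familiar from the protection of circuits against probing \cite{ISW}. Here all values of the masks are laid out side by side. A related step in \cite{DR} arranges that the same local patterns occur in all macrotiles. We need them to occur equally often.

\begin{lemma}\label{lemBal}
For each finite set $\Delta$ there are an integer $m$ and a finite set $\Delta'$ with the following property. For every $(M,\Delta)$ tile set $V$ there are a tile set $B(V)$, with colours in $(\Z/M\Z)^2\times\Delta'$, and a simulation $S_B$ of $V$ by $B(V)$ with zoom $6m$, such that
\begin{enumerate}
\item the number of times that a given tile occurs in $S_B(t)$ depends only on the position of $t$, and
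\item a fixed algorithm, running in time polynomial in $\log M$, computes the tiles of $B(V)$ whose west colour begins with $z$ from $M$, $z$ and the tiles of $V$ with position $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The macrotiles.}
Let $\Delta=\{0,\dots,|\Delta|-1\}$. Choose coprime odd integers $m_0,m_1>|\Delta|$ and set $m=m_0m_1$. The index of $m_i$ is read modulo two. Given a tile $t$ with position $z$, define $a,b\in\Z/m\Z$ by
\[
a\equiv\mathsf w\ (m_{z_1}),\qquad a\equiv\mathsf e\ (m_{z_1+1}),\qquad
b\equiv\mathsf s\ (m_{z_2}),\qquad b\equiv\mathsf n\ (m_{z_2+1}).
\]
Let $J_z$ be the set of pairs $(a,b)$ that arise from tiles of $V$ with position $z$.

The pattern $S_B(t)$ consists of $m\times m$ \emph{cells} of size $6\times6$, indexed from the southwest by $p,q\in\{0,\dots,m-1\}$. In the cell $(p,q)$ set, modulo $m$,
\[
x=a+p+q,\qquad y=b+p-q .
\]
The site in column $i$ and row $j$ of the cell has the \emph{address} $(z,i,j)$, and a \emph{column value} and a \emph{row value} given by the table
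\[
\begin{array}{l|cccccc}
i\text{ or }j&0&1&2&3&4&5\\ \hline
\text{column value}&p&q&y&x&*&p\\
\text{row value}&q&p&x&y&*&q
\end{array}
\]
where $*$ is a blank. Continue these formulae periodically beyond the macrotile, replacing $z$ in the address by $z+e_1$ to the east and by $z+e_2$ to the north. A vertical edge is coloured by the address and row value of the site to its right. A horizontal edge is coloured by the address and column value of the site above it. We make two amendments.
\begin{itemize}
\item On the west and east sides of the macrotile, $y$ is replaced by $*$, and $x$ by its residue modulo $m_{z_1}$ and $m_{z_1+1}$, respectively. On the south and north sides, $x$ is replaced by $*$, and $y$ by its residue modulo $m_{z_2}$ and $m_{z_2+1}$, respectively.
\item In each cell, the two edges crossed by the path $(3,3),(4,3),(4,4)$ carry an extra bit $\chi$, which is one exactly when $(x,y)\in J_z$. The two edges crossed by the path $(5,5),(5,4),(4,4)$ carry an extra bit $\chi'$, which is one exactly when $p=q=0$.
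\end{itemize}
Let $B(V)$ be the set of all tiles that occur in the patterns $S_B(t)$, $t\in V$. Part (b) is clear, because the number of tiles of $V$ with a given position is bounded in terms of $\Delta$.

The outer columns of a cell have the value $p$ and its outer rows have the value $q$. So the values of a site tell which of its edges lie on a side of the macrotile. Consequently a tile is determined by its address, its two values and its extra bits. Conversely, these data can be read from its colours. Since $(x,y)=(a,b)\in J_z$ when $p=q=0$, no tile has $(\chi,\chi')=(0,1)$.

\smallskip\noindent\emph{The simulation.}
The residues on the four sides of $S_B(t)$ are $\mathsf w+q$, $\mathsf e+q$, $\mathsf s+p$ and $\mathsf n+p$. Apart from these, the sides show only addresses, blanks and the counters $p,q$. This gives injectivity and Definition \ref{defSim}.a.

Consider any legal rectangle over $B(V)$. The addresses divide it into cells. In a complete cell, $z$ is constant, row values are constant along rows, and column values are constant along columns. Where a row and a column with the same letter cross, their values agree. So the cell has well defined values $z,p,q,x,y$. The tiles at $(3,3)$ and $(5,5)$ force $\chi$ and $\chi'$ to be given by the formulae above. Thus the five values determine the cell.

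Passing to the next complete cell to the east adds $(1,0)$ to $(p,q)$, modulo $m$. Unless $p=m-1$, it also preserves $z$ and adds $(1,1)$ to $(x,y)$. Passing north adds $(0,1)$ to $(p,q)$ and, unless $q=m-1$, preserves $z$ and adds $(1,-1)$ to $(x,y)$. So the cells with $p=q=0$ are the southwest corners of the squares of a $6m$--grid, and macrotiles can occur only on this grid. On a grid square inside the rectangle, $z$, $a=x-p-q$ and $b=y-p+q$ are constant. In its corner cell $\chi'=1$, hence $\chi=1$, hence $(a,b)\in J_z$. So the square carries a macrotile.

\smallskip\noindent\emph{The count.}
Fix $z$, $a$ and $b$. As $m$ is odd, any two of the four quantities $p,q,x,y$ run exactly once through $(\Z/m\Z)^2$ when $(p,q)$ does. For each $(i,j)\neq(4,4)$, the tile with address $(z,i,j)$ is a function of two of these quantities, and the function does not involve $a$ or $b$. At $(3,3)$ and $(4,3)$ use $x,y$. At $(5,5)$ and $(5,4)$ use $p,q$. Elsewhere use a pair that includes the letters of the row and the column. So these tiles occur with multiplicities that do not depend on $a$ and $b$.

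The tile at $(4,4)$ shows only its address and $(\chi,\chi')$. The pair $(1,1)$ occurs once, $(1,0)$ occurs $|J_z|-1$ times, and $(0,0)$ occurs $m^2-|J_z|$ times. This proves (a).
\end{proof}

\subsection{Self--simulation}

Fix a deterministic universal Turing machine with a one sided tape and polynomial overhead. Let $M$ be a power of two and $\kappa=3\log_2M$. The following is the construction of \cite[\S2]{DRS}, which we recall in the form that we need.

\begin{lemma}\label{lemDRS}
There is a finite set $\Delta_0$ and, for every program $P$ and every $M$ that is large enough in terms of the length $|P|$, an $(M,\Delta_0)$ tile set $U(P,M)$ with the following properties.
\begin{enumerate}
\item The tiles with position $z$ can be computed from $(P,M,z)$ in time polynomial in $|P|+\log M$.
\item Suppose that the machine, running $P$, halts within $M/4$ steps on every input $(P,M,c_1,\dots,c_4)$ with $c_i\in\{0,1\}^\kappa$. Then $U(P,M)$ simulates, with zoom $M$, the tile set that consists of the accepted quadruples $(c_1,\dots,c_4)$.
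\item The three outermost layers of positions in the $M\times M$ square are blank, except for $\kappa$ straight wires that meet the middle of each side at a right angle.
\end{enumerate}
\end{lemma}

\begin{proof}
Each position is given a role from a fixed finite list, and the role determines the allowed quadruples of symbols. A blank position allows only four blanks. A piece of wire, which may be straight, bent or a crossing, copies bits between edges.

The central square of side $M/2$ carries the standard encoding by tiles of a computation, in which each row is the configuration of the machine that follows the one below it. A halted configuration is repeated, and the top row must be accepting. The bottom row is the initial configuration. In it, the program and the arguments $P$ and $M$ are prescribed by the roles. The $4\kappa$ bits of $c_1,\dots,c_4$ arrive on wires from the middles of the four sides. Each wire has a bounded number of bends and is routed so that (c) holds. All other positions are blank.

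The role of a position is found by comparing its coordinates with those of the bends and, in the bottom row, by looking up a digit of $P$ or $M$. This gives (a). The positions define the grid in Definition \ref{defSim}.b. A grid square with given boundary bits has exactly one legal filling if the quadruple is accepted, and none otherwise. This gives (b).
\end{proof}

Following \cite{DRS} again, we add redundancy. Let $V(P,M)$ be the tile set whose tiles are the legal $5\times5$ patterns over $U(P,M)$. The four colours of such a \emph{window} are its $4\times5$ and $5\times4$ subpatterns, so neighbouring windows match when they agree on their overlap. If we give a window the position of its centre, then $V(P,M)$ is an $(M,\Delta)$ tile set, with $\Delta$ depending only on $\Delta_0$. It is nonempty, since there are blank windows.

\begin{proposition}\label{propSelf}
There are a nonempty tile set $T$ and a simulation $S$ of $T$ by itself, with some zoom $L\ge2$, such that
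\begin{enumerate}
\item every legal pattern on the ring of twelve sites around a $2\times2$ square has exactly one legal extension to that square,
\item if $t$ is the centre of a legal $3\times3$ pattern $\pi$, then the tiles of $S(\pi)$ at distance one from $S(t)$ depend only on $t$, and
\item the number of times that a given tile occurs in $S(t)$ is independent of $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sets $\Delta$ and $\Delta'$ do not depend on the program or on $M$. So for large $M$ we may code the colours in Lemma \ref{lemBal} by strings of $\kappa$ bits, using $2\log_2M$ of them for $z$. Let $P$ be a program that, on the input $(P',M,c_1,\dots,c_4)$, accepts exactly when $(c_1,\dots,c_4)$ codes a tile of $B(V(P',M))$. It reads $z$ from the west colour, lists the tiles of $U(P',M)$ at the $25$ positions around $z$, lists the windows, and applies Lemma \ref{lemBal}.b. Its running time is polynomial in $|P'|+\log M$, and its text does not depend on $M$.

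Now fix $M$ so large that Lemma \ref{lemDRS}.b applies to $P$, and set $T=V(P,M)$. Then $U(P,M)$ simulates $B(T)$.

By Lemma \ref{lemDRS}.c, a macrotile of $U(P,M)$ has a unique legal extension by a margin of width two or three, obtained by prolonging the wires. Replace each site of the macrotile by its window in this extension. Legal patterns over $T$ on a rectangle correspond bijectively to legal patterns over $U(P,M)$ on the rectangle enlarged by a margin of width two. So we obtain a simulation $S_U$ of $B(T)$ by $T$. Set
\[
S_0=S_U\circ S_B,\qquad S=S_0\circ S_0,\qquad L=(6mM)^2 .
\]

(a) Let the ring be the boundary of $\{0,\dots,3\}^2$. Its windows cover $\{-2,\dots,5\}^2$. The ring sites whose windows contain a given point form the intersection of the ring with a rectangle that contains one of its corners. This set is connected, so those windows agree at the point. Hence the ring defines a pattern over $U(P,M)$ on $\{-2,\dots,5\}^2$. It is legal, because every bond lies in the window of a corner. Its four central windows give the extension, and any extension must be given by them.

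(b) For $S_U$ this holds because the margin of width three is determined by the macrotile. It carries over to $S$, since every site adjacent to $S(t)$ is adjacent to one of the $S_U$--macrotiles that make up $S(t)$.

(c) By Lemma \ref{lemBal}.a, the tile counts of $S_0(t)$ depend only on the position of $t$. Every position occurs exactly $(6m)^2$ times in $S_0(t)$. So the tile counts of $S_0(S_0(t))$ do not depend on $t$.
\end{proof}

\subsection{Verification of the Hypotheses}

\begin{proof}[Proof of Theorem \ref{thmTiles}]
Let $T$, $S$ and $L$ be as in Proposition \ref{propSelf}. We call the macrotiles of the simulation $S^k$ \emph{$k$--tiles}. We check the four parts of Definition \ref{defAdm} with $c=10L^3|T|^4$.

\smallskip\noindent\emph{Case $d=2$.}

(a) The $k$--tiles are arbitrarily large legal squares, so tilings exist by compactness. In a tiling the $k$--tiles form a unique $L^k$--grid, which can be read from any square of side $2L^k$. Let $g_k$ be its offset.

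(b) Choose $K=L^k$ with $2\rho+1\le K<3L\rho$. The pattern $\pi$ is legal on the four rectangles $Q_{c\rho}\cap\{\pm v_i>\rho\}$. Adjacent rectangles overlap in squares of side at least $2K$, so they have the same grid of $k$--tiles. Some $2\times2$ group of grid squares covers $Q_\rho$. The twelve grid squares around it lie in $Q_{3K}$, and each lies in one of the four rectangles. They therefore decode to a legal ring. Fill it by Proposition \ref{propSelf}.a and put the four resulting $k$--tiles on the group. This gives $\pi^\circ$. Since the filling is unique, we also see that
\begin{equation}\label{eqUnique}
\text{two legal patterns on $Q_{c\rho}$ that agree outside $Q_\rho$ are equal.}
\end{equation}

(c) With the same $K$, the pattern on $Q_\rho$ is determined by the offset of the grid and four $k$--tiles. There are at most $K^2|T|^4\le c\rho^2$ choices.

(d) Now choose $k$ with $\rho\le L^k<L\rho$ and set $K=L^{k+2}$. In a given configuration, call a $K\times K$ square \emph{good} if it carries a $(k+2)$--tile and the concentric square of side $3K$ is legal. By Definition \ref{defSim}.b, distinct good squares are disjoint, and the origin lies in a good square if $Q_{2K}$ is legal.

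We claim that the sum of $f_v$ over the sites of a good square is always the same. Let the square carry $S^{k+2}(t)$. The surrounding square of side $3K$ is the image under $S^{k+1}$ of a legal pattern with $S(t)$ in its middle. Let $t'$ be a tile of $S(t)$. The sum of $f_v$ over the sites of $S^{k+1}(t')$ involves only sites within distance $L^k$ of it. The pattern there is the image under $S^k$ of $S(t')$ and the tiles at distance one from $S(t')$. By Proposition \ref{propSelf}.b this sum is a function of $t'$ alone. Summing over the tiles of $S(t)$ and using Proposition \ref{propSelf}.c proves the claim.

Let $\bar f$ be the mean of $f_v$ over a good square, and set
\[
\hat f=\begin{cases}0&\text{if the origin lies in a good square,}\\ f-\bar f&\text{otherwise.}\end{cases}
\]
This function depends only on the pattern in $Q_{2K}\subset Q_{c\rho}$. The sum of $f_v-\bar f$ over each good square of a torus configuration vanishes, which gives the required identity. The other properties are immediate.

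\smallskip\noindent\emph{Case $d\ge3$.}
Use the planar rules in the first two directions, and require equal tiles along bonds in the other directions. A legal pattern on a cube is then a stack of identical layers, so (a) and (c) follow from the planar case.

For (b), all layers of $\pi$ agree outside the planar square of radius $\rho$, and the layers that miss $Q_\rho$ are legal. By \eqref{eqUnique} the latter all coincide. Let $\pi^\circ$ be the stack of copies of this layer.

For (d), let $f'$ be the function of planar patterns obtained by evaluating $f$ on the stack of their copies. Evaluate it on the layer through the origin, and set $\bar f=\overline{f'}$ and $\hat f=f-f'+\widehat{f'}$. The identity follows by applying the planar one in each layer. The function $\hat f$ vanishes on legal patterns. At each pattern it equals either $f-f'$ or $f-\bar f$, so $\|\hat f\|\le2\|f\|$.
\end{proof}

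%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Bound on Logarithms}\label{appLog}
%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. See also \cite{Uel}. Consider finitely many polymers with a symmetric and reflexive incompatibility relation $\nsim$, and functions $z_0,a,b\ge0$ with
\[
\sum_{S'\nsim S}z_0(S')\,e^{a(S')+b(S')}\le a(S)\qquad\text{for all }S .
\]
Then for all activities with $|z|\le z_0$, the partition function is the exponential of the Mayer series. This is a sum, over clusters $\mathcal C$ of polymers, of monomials $\Phi(\mathcal C,z)$ with real coefficients in the activities of the polymers of $\mathcal C$. Moreover
\[
\sum_{\mathcal C\nsim S}|\Phi(\mathcal C,z_0)|\,e^{\sum_{S'\in\mathcal C}b(S')}\le a(S).
\]

\begin{lemma}\label{lemLog}
Let $\cO$ be a finite set of objects $o$, with nonempty supports $X_o\subset\Lambda$ and weights $\omega_o\ge0$. Assume that, for all $v\in\Lambda$,
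\begin{equation}\label{eqLogHyp}
\sum_{o:\ v\in X_o}\omega_o\,e^{3\lambda_n(X_o)}\le\eta\le\ell_n^{-d}.
\end{equation}
For $S\subset\cO$ let $\supp S=\bigcup_{o\in S}X_o$. Let $F(S,\phi)$ depend only on $\phi$ in $\supp S$, obey $F(\emptyset,\phi)=1$ and $|F(S,\phi)|\le\prod_{o\in S}\omega_o$, and factorize over families with disjoint supports. Then
\[
\sum_{S\subset\cO}F(S,\phi)=\exp\sum_XE(X,\phi),
\qquad
\sum_{X\ni v}e^{\lambda_n(X)}\|E(X,\cdot)\|\le\eta ,
\]
where $E(X,\phi)$ is a uniformly convergent power series, with real coefficients, in the $F(S,\phi)$ with $\supp S\subset X$.
\end{lemma}

\begin{proof}
The polymers are the nonempty families $S$ that are connected through overlaps of supports. Two polymers are incompatible if their supports meet, and the activity is $F(S,\phi)$. The sum on the left is the partition function of this system. Set
\[
z_0(S)=\prod_{o\in S}\omega_o,\qquad b(S)=\sum_{o\in S}\lambda_n(X_o),\qquad a(S)=\eta\,|\supp S|\le b(S),
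\]
and $\tilde\omega_o=\omega_oe^{2\lambda_n(X_o)}$.

Every polymer containing $o$ has a spanning tree rooted at $o$. We claim that the sum of $\prod\tilde\omega_{o'}$ over the trees rooted at $o$ is at most $\tilde\omega_oe^{\lambda_n(X_o)}$. Indeed, by induction on the depth and \eqref{eqLogHyp}, this sum is at most
\[
\tilde\omega_o\exp\Big\{\sum_{o':\ X_{o'}\cap X_o\neq\emptyset}\tilde\omega_{o'}e^{\lambda_n(X_{o'})}\Big\}
\le\tilde\omega_o\,e^{\eta|X_o|}\le\tilde\omega_o\,e^{\lambda_n(X_o)} .
\]
Using \eqref{eqLogHyp} once more, $\sum_{S:\,v\in\supp S}z_0(S)e^{2b(S)}\le\eta$ for every $v$. This gives the Koteck\'y--Preiss condition, also for an auxiliary polymer with support $\{v\}$, activity zero and $a=\eta$.

Let $E(X,\phi)$ be the sum of the Mayer terms of the clusters whose total support is $X$. For such a cluster, $\lambda_n(X)\le\sum_{S'\in\mathcal C}b(S')$. The bound for the auxiliary polymer is then the desired estimate.
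\end{proof}

\end{document}
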